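# Non-uniqueness without forcing for the SQG and generalized SQG equations in every supercritical Sobolev space

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $0\le\alpha<2$ we construct a compactly supported initial datum from which the unforced $\alpha$-SQG equation has a continuum of solutions. All of them are continuous in time with values in $W^{s,p}$, simultaneously for all $s<\alpha+2/p$. This removes the force from the theorem of Castro, Faraco, Mengual and Solera and proves the non-uniqueness half of their conjecture on the uniqueness threshold. The proof combines an infinite chain of near-collisions between vortex dipoles with an adiabatic estimate that keeps every vortex core smooth.

## 1. Introduction

Identify $\mathbb R^2$ with $\mathbb C$, so that $x^\perp=ix$. For $0\le\alpha<2$ we study

$$\partial_t\theta+v\cdot\nabla\theta=0,\qquad v=K*\theta,\qquad K(x)=\frac{x^\perp}{|x|^{2+\alpha}}=-\nabla^\perp G(x).\tag{1.1}$$

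Here $G=\alpha^{-1}|x|^{-\alpha}$ if $\alpha>0$, $G=-\log|x|$ if $\alpha=0$, and $K*\theta$ means $-\nabla^\perp(G*\theta)$. Up to a constant factor in $\theta$, this is the law $v=-\nabla^\perp\Lambda^{\alpha-2}\theta$. The case $\alpha=0$ is the Euler equation and $\alpha=1$ is SQG.

### Previous results

Castro, Faraco, Mengual and Solera [CFMS] conjectured that the threshold for uniqueness in $W^{s,p}$ is $s=\alpha+2/p$.

**With a force.** Extending Vishik's theorem [V], they proved the following. If $0\le\alpha\le1$ and $0\le s<\alpha+2/p$, there is a force in $L^1_t(W^{s,p}\cap\dot H^{(\alpha-2)/2})$ for which uncountably many solutions in $L^\infty_t(W^{s,p}\cap\dot H^{(\alpha-2)/2})$ start from zero. Mengual and Solera [MS] treated the forced dissipative equations.

**Without a force, $\alpha>0$.** The results I know come from convex integration and have low regularity. They reach $\Lambda^{-1}\theta\in C^\gamma$ for $\gamma<(1+2\alpha)/3$ [BSV, DGR, IL, Z]. For SQG on the torus, Bruè, Jin and Nguyen [BJN] obtained $\theta\in C_tL^p$ with $p=\frac43+10^{-5}$. None of these reaches Resnick's existence class $L^\infty_tL^2$ [R].

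**Without a force, $\alpha=0$.** Choi [Ch], Coiculescu [Co], and Hou, Qin, Song and Zhang [HQSZ] recently proved non-uniqueness with vorticity in every $L^p$, $p<\infty$. This is the case $\alpha=s=0$ of the conjecture.

### The result

**Theorem 1.** Let $0\le\alpha<2$. There are an initial datum $\theta^\circ$ and a continuum of distinct weak solutions of the unforced equation (1.1) on $[0,1]\times\mathbb R^2$ with $\theta(0)=\theta^\circ$. Each has the following properties.

1. It is supported in the unit disc and has mean zero, and
$$\theta\in C\big([0,1];W^{s,p}\cap\dot H^{\frac{\alpha-2}2}\big)\qquad\text{for all }1\le p\le\infty,\quad 0\le s<\alpha+\tfrac2p .$$
2. The velocity is bounded and continuous, and $|v(t,x)-v(t,x')|\le Cr|\log r|^C$ for $r=|x-x'|\le\frac12$.
3. It is renormalized. It conserves the Hamiltonian $\|\theta\|^2_{\dot H^{(\alpha-2)/2}}$ and every $L^q$ norm, $1\le q<\infty$.

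For any one pair $(s,p)$ as above, the $C_tW^{s,p}$ norms can be made arbitrarily small.

Compared with [CFMS], there is no force, a single datum serves the whole supercritical range, and $1<\alpha<2$ is included. For SQG, uniqueness fails in $C_t(C^\gamma\cap H^s)$ for all $\gamma<1$ and $s<2$, and in particular in Resnick's class. For Euler, the new range is $0<s<2/p$. The exponent of the logarithm is not optimized.

The range of $s$ is sharp up to the endpoint, by the usual energy argument. If $s>\alpha+2/p$, two compactly supported solutions $\theta_1,\theta_2\in L^\infty_tW^{s,p}$ with the same datum have Lipschitz velocities. Their difference $\vartheta$ satisfies
$$\tfrac12\tfrac d{dt}\int\vartheta\,G*\vartheta=\int\vartheta\,v_1\cdot\nabla G*\vartheta\lesssim\|\nabla v_1\|_\infty\int\vartheta\,G*\vartheta ,$$
so it vanishes.

### Outline

The datum is a sequence of dipoles, each made of two smooth vortex cores. Dipole $k+1$ is smaller than dipole $k$ and is aimed to meet it at a time $t_k$, where $t_k\to0$. If the two pass close to each other, dipole $k$ is deflected and misses dipole $k-1$ by a wide margin. If they pass far apart, dipole $k$ stays on course. A choice made at an arbitrarily small scale therefore reaches the largest scale in finite time.

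The main difficulty is that the cores must stay smooth for a number of turnovers that tends to infinity with $k$, in an equation with no global regularity theory when $\alpha>0$. Section 2 resolves this.

Several ideas come from elsewhere. Transmitting a perturbation from small to large scales through truncated systems underlies [Ch, Co, HQSZ], where the amplifier is an exponential instability. Alternation between consecutive scales appears in Coiculescu–Palasek [CP]. Section 2 combines Arnold's second-variation energy [A] with the bounded-derivative method for singular limits [BK, S]; see [DG] for well-prepared viscous vortices in an external flow. The deflection is computed from Darwin's drift [D].

## 2. One vortex in a slowly varying field

Fix $0\le\kappa\in C_c^\infty((1,2))$ with $2\pi\int I\kappa(I)\,dI=1$. The radial function
$$\bar\Theta(y)=\int_{|y|^2/2}^\infty\kappa(I)\,dI$$
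has integral one and is a steady solution of (1.1). Constants in this section depend only on $\alpha$ and $\kappa$. We write $B_3=\{|y|<3\}$.

**Proposition 2.** There is $C_0$ with the following property. Let $T\le1$, $\nu\ge1$ and $|\mu|\ge C_0\nu$. Let $w$ be a smooth divergence-free field, and let $\Theta$ be a smooth compactly supported solution of
$$\partial_t\Theta+(\mu K*\Theta+w)\cdot\nabla\Theta=0\quad\text{on }[-1,T]\times\mathbb R^2.\tag{2.1}$$
Assume that $\Theta=\bar\Theta$ and $w=0$ for $t$ near $-1$, that $\int y\,\Theta\,dy=0$ for all $t$, and that
$$|\partial_t^j\partial_y^\beta w|\le\nu\quad\text{on }[-1,T]\times B_3,\qquad j+|\beta|\le20 .$$
Then $\operatorname{supp}\Theta(t)\subset B_3$ and $\|\Theta(t)\|_{C^5}\lesssim1$ for all $t$. Moreover, for smooth $\varphi(y)$,
$$\Big|\int\varphi\,\partial_t^j\Theta\,dy\Big|\lesssim\nu\,\|\nabla^2\varphi\|_{C^{20}(B_3)},\qquad1\le j\le20.\tag{2.2}$$

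The point is that these bounds do not depend on $\mu$.

### 2.1. Level curves

Write $w=\nabla^\perp P$ and $\psi=G*\Theta$. In the coordinates $y=\sqrt{2J}e^{i\phi}$, the flow in (2.1) is $\dot J=-\partial_\phi H$, $\dot\phi=\partial_JH$, with $H=-\mu\psi+P$.

Initially the images of the circles $\{J=I\}$, $1\le I\le2$, are graphs $J=I+h(t,I,\phi)$. We work on a time interval where this persists. Put
$$p=(I,\phi)\in\mathbb A=[1,2]\times\mathbb T,\qquad X=\sqrt{2(I+h)}\,e^{i\phi},\qquad X_0=\sqrt{2I}\,e^{i\phi}.$$
In this section a prime denotes evaluation at $p'$. We have
$$\Theta=\int\kappa(I)\mathbf 1_{\{J<I+h\}}\,dI,\qquad\nabla\psi(y)=\int_{\mathbb A}G(y-X')(X'_\phi)^\perp\kappa'\,dp'.\tag{2.3}$$
The graphs move according to $\partial_th=-\partial_\phi[H(t,X)]$, that is,
$$\partial_th+\mu F[h]+\partial_\phi[P(t,X)]=0,\tag{2.4}$$
where
$$F[h]=-\partial_\phi[\psi(X)]=\int_{\mathbb A}G(X-X')\,X_\phi^\perp\cdot(X'_\phi-X_\phi)\,\kappa'\,dp'.$$
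Thus $F[0]=0$, $h=0$ near $t=-1$, and $h$ has zero mean in $\phi$ for every $I$.

Let $\|\cdot\|$ be the norm of $L^2(\mathbb A,dp)$. Let $\|\cdot\|_\kappa$ and $\langle\cdot,\cdot\rangle_\kappa$ refer to $L^2(\mathbb A,\kappa\,dp)$, and let $\|\cdot\|_*$ denote either norm. Assign to $D=\partial_t^j\partial_p^\beta$ the order $|D|=j+2|\beta|$. Define
$$\mathcal E=\sum_{|D|\le20}\|Dh\|_\kappa+\sum_{|D|\le19}\|Dh\|,$$
$$\mathcal S_m=\sum_{|D|\le m}\|\partial_\phi Dh\|,\qquad\mathcal S=\mathcal S_{18}+\sum_{|D|\le19}\|\partial_\phi Dh\|_\kappa ,$$
with $\mathcal S_m=0$ for $m<0$. Poincaré's inequality in $\phi$ and the embedding $H^4(\mathbb A)\subset C^2(\mathbb A)$ give
$$\|Dh\|_*\le\|\partial_\phi Dh\|_*\ \text{ for all }D,\qquad\|Dh\|_{C^2}\lesssim\mathcal S\ \text{ for }|D|\le10.\tag{2.5}$$

We assume that $\mathcal S\le c_0$ and $\nu/|\mu|\le c_0$ for a small constant $c_0$, and prove that $\mathcal S\lesssim\nu/|\mu|$.

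### 2.2. The linearized operator

A variation $f$ of $h$ changes $\int\varphi\Theta$ by $\int_{\mathbb A}\varphi(X)f\kappa\,dp$. Hence the linearization of $F[h]+\mu^{-1}\partial_\phi[P(t,X)]$ is $\partial_\phi\mathcal L$, where
$$\mathcal Lf=\omega f-\mathcal Kf,\qquad\omega=\mu^{-1}(\partial_JH)(t,X),\qquad\mathcal Kf=\int_{\mathbb A}G(X-X')f'\kappa'\,dp'.$$
The operator $\mathcal L$ is symmetric for $\langle\cdot,\cdot\rangle_\kappa$. Write $\mathcal L_0=\omega_0(I)-\mathcal K_0$ for its value at $h=0$, $P=0$.

Put $\bar\alpha=\max(\alpha,1)<2$. By (2.5), $|X-X'|\simeq|p-p'|$, so $|G(X-X')|\lesssim|p-p'|^{-\bar\alpha}$. Since $G(X_0-X_0')$ is rotation invariant, each of
$$G(X-X')-G(X_0-X_0'),\qquad\partial_tG(X-X'),\qquad(\partial_\phi+\partial_{\phi'})G(X-X')$$
is $O(c_0|p-p'|^{-\bar\alpha})$. By (2.3) it follows that
$$|\omega-\omega_0|+|\partial_t\omega|+|\partial_\phi\omega|\lesssim c_0 .$$
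Schur's test now shows that $\mathcal L-\mathcal L_0$, $\partial_t\mathcal L$ and $[\partial_\phi,\mathcal L]$ have operator norm $O(c_0)$ for both norms. It also gives, for $f$ with zero mean in $\phi$,
$$\|\mathcal Kf\|\lesssim\|f\|_\kappa,\qquad\|\partial_\phi\mathcal Kf\|\lesssim\|\partial_\phi f\|_\kappa.\tag{2.6}$$

**Lemma 3.** We have $\omega\simeq1$. If $f$ has zero mean in $\phi$, then
$$\|f\|_\kappa^2\lesssim\langle\mathcal Lf,f\rangle_\kappa+|\langle f,X_0\rangle_\kappa|^2,\tag{2.7}$$
$$\|\partial_\phi f\|_*\lesssim\|\partial_\phi\mathcal Lf\|_*+|\langle f,X_0\rangle_\kappa|.\tag{2.8}$$

*Proof.* Let $r=\sqrt{2I}$ and $G_m(I,I')=\int_{\mathbb T}G(r-r'e^{i\phi})\cos m\phi\,d\phi$. For $r\ne r'$,
$$G_1>G_2>G_3>\dots>0 .$$
For $\alpha=0$ this follows from $G_m=\frac\pi m\big(\min(r,r')/\max(r,r')\big)^m$. For $\alpha>0$, $G$ is a positive superposition of Gaussians $e^{-u|x|^2}$. The corresponding coefficient of a Gaussian is $2\pi e^{-u(r^2+r'^2)}\mathsf I_m(2urr')$, and the modified Bessel functions $\mathsf I_m$ are positive and decrease strictly in $m$ [DLMF, §10.37].

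By (2.3), $r\omega_0(I)=\int G_1r'\kappa'\,dI'>0$. Thus $\omega\simeq\omega_0\simeq1$.

On the angular modes $\pm m$, the quadratic form of $\mathcal L_0$ is $2\pi$ times
$$\mathfrak q_m(f)=\int\omega_0|f|^2\kappa\,dI-\iint G_m\,f\,\overline{f'}\,\kappa\kappa'\,dI\,dI' .$$
The formula for $\omega_0$ gives
$$\mathfrak q_1(f)=\frac12\iint G_1\,rr'\Big|\frac fr-\frac{f'}{r'}\Big|^2\kappa\kappa',\qquad\mathfrak q_m(f)\ge\mathfrak q_1(|f|)+\iint(G_1-G_m)|f||f'|\kappa\kappa' .$$
So $\mathcal L_0\ge0$ on functions with zero mean in $\phi$, and its null space there is spanned by the two components of $X_0$.

The right side of (2.7), with $\mathcal L_0$ in place of $\mathcal L$, is therefore a strictly positive form. It is a compact perturbation of $\int\omega_0f^2\kappa$, because $\mathcal K_0$ has a weakly singular kernel. Hence it is coercive.

Apply this to $\partial_\phi f$ and use $|\langle\partial_\phi f,X_0\rangle_\kappa|=|\langle f,X_0\rangle_\kappa|$. This gives the weighted case of (2.8) for $\mathcal L_0$. The unweighted case follows from $\omega_0\partial_\phi f=\mathcal L_0\partial_\phi f+\mathcal K_0\partial_\phi f$ and (2.6). Replacing $\mathcal L_0$ by $\mathcal L$ produces errors of relative size $O(c_0)$, which we absorb. ∎

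### 2.3. The differentiated equation

**Lemma 4.** Define $\mathcal R_D$ by
$$\partial_tDh+\mu\,\partial_\phi\mathcal LDh=\mathcal R_D.\tag{2.9}$$
Then
$$\|\mathcal R_D\|_*\lesssim|\mu|(\mathcal S_{|D|-2}+\mathcal S^2)+\nu,\tag{2.10}$$
in the weighted norm if $|D|\le20$ and in the unweighted norm if $|D|\le19$. Also, for $|D|\le20$,
$$|\langle Dh,X_0\rangle_\kappa|\lesssim\mathcal S_{|D|-2}+\mathcal S^2+\mathcal S\|Dh\|_\kappa.\tag{2.11}$$

*Proof.* Write $p'=p+q$, with the angular part of $q$ in $[-\pi,\pi]$. Put
$$\Delta_qf(p)=\frac{f(p+q)-f(p)}{|q|},\qquad\mathbf h_q=(h,\,h_\phi,\,\Delta_qh,\,\Delta_qh_\phi).$$
By the fundamental theorem of calculus, $X'-X=|q|\,\Xi_1$ and $X_\phi'-X_\phi=|q|\,\Xi_2$. Here $\Xi_1,\Xi_2$ are smooth functions of $(p,\mathbf h_q)$ for small $\mathbf h_q$, their derivatives are bounded uniformly in $q$, and $|\Xi_1|\simeq1$. Therefore
$$F[h](p)=\int\kappa(p+q)\,\Phi_q(p,\mathbf h_q(p))\,dq,$$
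where $\Phi_q$ and each of its derivatives in $(p,\mathbf h)$ is $O(|q|^{1-\bar\alpha})$. Since $F[0]=0$, we may subtract $\Phi_q(p,0)$ and assume that it vanishes.

Apply $D\ne\mathrm{id}$ at fixed $q$. No boundary terms arise, because $\kappa$ has compact support in $(1,2)$. The term $\kappa\,\partial_{\mathbf h}\Phi_q\cdot D\mathbf h_q$ integrates to the linearization of $F$ applied to $Dh$. Every other term has the form
$$\partial^{\beta_1}\kappa(p+q)\,(\partial_p^{\beta_2}\partial_{\mathbf h}^m\Phi_q)\,D_1\mathbf h_q\cdots D_m\mathbf h_q,\qquad2|\beta_1|+2|\beta_2|+\sum_l|D_l|=|D|,$$
with $|D_1|\ge\dots\ge|D_m|\ge1$. We use the spare factor $|q|$ on the highest derivative:
$$|q|\,|D_1\mathbf h_q(p)|\lesssim f(p)+f(p+q),\qquad f=|D_1h|+|\partial_\phi D_1h| .$$
The remaining kernel $|q|^{-\bar\alpha}$ is integrable. The other factors have order at most $10$, so they are $O(\mathcal S)$ pointwise by (2.5). Young's inequality gives the following bounds.

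- If $m=1$, then $|D_1|\le|D|-2$, and the term is $O(\mathcal S_{|D|-2})$ in the unweighted norm. The same holds for $m=0$, with $D_1=\mathrm{id}$, since $\partial_p^{\beta_2}\Phi_q(p,0)=0$.
- If $m\ge2$ and $|D_1|\le18$, the term is $O(\mathcal S^2)$ in the unweighted norm.
- If $m\ge2$ and $|D_1|=19$, then $|D|=20$ and $\beta_1=0$. The factor $\kappa(p+q)$ is undifferentiated, so the weighted norm is $\lesssim\mathcal S\|f\|_\kappa\lesssim\mathcal S^2$.

For $D=\mathrm{id}$, Taylor's formula gives a remainder $O(\mathcal S^2)$.

Next expand $\partial_\phi\big(D[P(t,X)]-\partial_JP\,Dh\big)$ by the chain rule. Each term is $O(\nu)$ times a possibly empty product of factors $D_lh$ or $\partial_\phi D_lh$, with $|D_l|\le\max(|D|-1,0)$. At most one factor has $|D_l|>10$. So these terms are $O(\nu)$ in the required norm. This proves (2.10).

If $D$ contains a $p$-derivative, (2.11) follows by integrating by parts once. If $D=\partial_t^j$, we use
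$$0=\int y\,\Theta\,dy=\frac13\int_{\mathbb A}(2I+2h)^{3/2}e^{i\phi}\kappa\,dp .$$
Differentiating $j$ times, or using Taylor's formula when $j=0$, gives $\langle Dh,X\rangle_\kappa=O(\mathcal S^2)$. Finally, $|X-X_0|\lesssim\mathcal S$. ∎

### 2.4. Proof of Proposition 2

First read (2.9) as an equation for $\partial_\phi\mathcal LDh$. By (2.8), (2.10) and (2.11), each term $\|\partial_\phi Dh\|_*$ occurring in $\mathcal S$ satisfies
$$\|\partial_\phi Dh\|_*\lesssim|\mu|^{-1}(\mathcal E+\nu)+\mathcal S_{|D|-2}+\mathcal S^2 .$$
Induction on $|D|$ and absorption of $\mathcal S^2$ yield
$$|\mu|\,\mathcal S\lesssim\mathcal E+\nu.\tag{2.12}$$
In particular, the right side of (2.10) is $O(\mathcal E+\nu)$.

Now let $f=Dh$. The large term in (2.9) cancels in the weighted energy, because $\langle\mathcal Lf,\partial_\phi\mathcal Lf\rangle_\kappa=0$. For $|D|\le20$ we get
$$\frac d{dt}\langle\mathcal Lf,f\rangle_\kappa=\langle(\partial_t\mathcal L)f,f\rangle_\kappa+2\langle\mathcal Lf,\mathcal R_D\rangle_\kappa\lesssim\mathcal E(\mathcal E+\nu).$$
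For $|D|\le19$, (2.6) and (2.12) give $|\mu|\,\|\partial_\phi\mathcal Kf\|\lesssim\mathcal E+\nu$. Hence
$$\frac d{dt}\int\omega f^2=\int(\partial_t\omega)f^2+2\int\omega f\,(\mathcal R_D+\mu\,\partial_\phi\mathcal Kf)\lesssim\mathcal E(\mathcal E+\nu).$$
Sum these inequalities and integrate from $t=-1$. By (2.7) and (2.11),
$$\mathcal E(t)^2\lesssim\nu^2+\int_{-1}^t\mathcal E^2 .$$
Gronwall's lemma gives $\mathcal E\lesssim\nu$, and then (2.12) gives $\mathcal S\lesssim\nu/|\mu|$.

For large $C_0$ this improves the assumption to $\mathcal S\le c_0/2$. The resulting smallness of $h$ in $C^2$ keeps the curves graphical and inside $B_3$. By continuity the estimates hold on all of $[-1,T]$.

Since $\|h\|_{C^5}\lesssim\|h\|_{H^9}\lesssim\mathcal S$, the inverse function theorem and (2.3) give $\|\Theta\|_{C^5}\lesssim1$. Finally,
$$\int\varphi\,\partial_t^j\Theta=\partial_t^{j-1}\int_{\mathbb A}\varphi(X)\,\partial_th\,\kappa\,dp=O\big(\nu\|\varphi\|_{C^{20}(B_3)}\big).$$
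The left side vanishes for affine $\varphi$. Subtracting the affine part of $\varphi$ gives (2.2). ∎

## 3. The finite systems

We choose constants $M$, $R$, $Y$ and $k_0$, in this order. In Sections 3–5, implicit constants are independent of these four, provided $k_0$ is large enough. The symbol $o(1)$ refers to $k_0\to\infty$. All estimates are uniform in the level $k\ge k_0$ and in the parameters $n,\lambda$ introduced below.

### 3.1. Scales and reference paths

Set
$$U_k=(k!)^{-2},\qquad t_k=k^{-60},\qquad\ell_k=U_kt_k,\qquad d_k=k^{-30}\ell_k,\qquad\delta_k=k^{-M}d_k .$$
These are the speed, meeting time, flight length, width and core size of dipole $k$. Its strength, direction and reference separation vector are
$$\Gamma_k=U_kd_k^{1+\alpha},\qquad e_k=e^{ik\pi/4},\qquad\xi_k^0=id_ke_k .$$
Note that $-\Gamma_kK(\xi_k^0)=U_ke_k$. The ratio of consecutive impulses is
$$\eta_k=\frac{\Gamma_{k+1}d_{k+1}}{\Gamma_kd_k}\simeq k^{-6-2\alpha},\qquad\text{so}\qquad k^{-10}\lesssim\eta_k\lesssim k^{-6}.$$

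With $t_+=\max(t,0)$, define the reference paths by
$$Z_k^0(t)=Q_k+U_k(t_+-t_k)e_k,\qquad Q_k=\sum_{l>k}U_l(t_{l-1}-t_l)e_l .$$
They meet consecutively: $Z_k^0(t_k)=Z_{k+1}^0(t_k)=Q_k$. Put
$$s_k=\tfrac12(t_k+t_{k+1}),\qquad W_k=(s_k,s_{k-1}),\qquad\rho_k(t)=U_k|t_+-t_k|+k^{-3}\ell_k .$$
The windows $W_k\ni t_k$ are disjoint.

Since $t_k-t_{k+1}=(60+o(1))t_k/k$, the triangle inequality gives
$$d_k\le k^{-27}\rho_k,\qquad k^{-4}\rho_k\lesssim\rho_{k+1}\le61\rho_k,\qquad\rho_l\le2\rho_k/k\quad(l\ge k+2).\tag{3.1}$$
Also $Q_k=(60+o(1))k^{-3}\ell_ke_{k+1}$, and $|xe_k+x'e_{k+1}|\ge\frac13(|x|+|x'|)$ for real $x,x'$. Hence
$$\tfrac13\rho_k\le|Z_k^0|\le61\rho_k,\qquad|Z_k^0+Z_{k+1}^0|\ge\tfrac14\rho_k,\qquad|Z_k^0-Z_{k+1}^0|\ge\tfrac12\rho_k\ \text{ if }t\notin W_k.\tag{3.2}$$

### 3.2. The system

Fix $n>k_0$ and $\lambda\in[0,1]$. Each level $k_0\le k\le n$ consists of a dipole and its image under $x\mapsto-x$. Its four cores are indexed by $a=(k,\epsilon,\sigma)$, with $\epsilon,\sigma\in\{\pm1\}$, and have strengths $\gamma_a=\epsilon\Gamma_k$.

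Fix a smooth $0\le\chi\le1$ with $\chi=0$ on $(-\infty,-1]$ and $\chi=1$ on $[0,\infty)$. Put
$$\chi_k(t)=\chi(k^{120}t),\qquad g_k=0\quad(k<n),\qquad g_n(t)=\lambda\,n^{-6}\ell_n\,ie_{n-1}\frac d{dt}\chi\Big(\frac t{s_n}-1\Big).$$
For $t\ge-1$ we solve
$$\partial_t\theta_a+\big(K*\theta_a+\chi_ku_a+\sigma g_k\big)\cdot\nabla\theta_a=0,\qquad u_a=\sum_{b\ne a}K*\theta_b,\tag{3.3}$$
$$\theta_a(-1,x)=\gamma_a\delta_k^{-2}\,\bar\Theta\Big(\frac{x-\sigma(Z_k^0(0)+\epsilon\xi_k^0/2)}{\delta_k}\Big).$$

The negative times serve only to prepare the shapes of the cores. For $t\ge0$, (3.3) is equation (1.1), apart from the translation $g_n$ of the smallest level during $[0,s_n]$. **The state at time $0$ does not depend on $\lambda$.**

**Lemma 5.** System (3.3) has a unique local smooth solution with disjoint compact supports. It continues as long as the supports remain bounded and uniformly separated and the $H^4$ norms remain bounded. Under such bounds it depends continuously on $\lambda$ in $L^2$.

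*Proof.* This is the standard energy method, as in [CCCGW]. While the supports are bounded and separated, the equations are unchanged if we cut off $G$ at large distances in the self-interaction and replace it by a $C_c^\infty$ function in $u_a$. The coupling is then smoothing. The self-interaction is a skew-adjoint Fourier multiplier $\mathcal A$ with a Lipschitz symbol, so
$$\Big|\int f\,\mathcal Af\cdot\nabla\theta\Big|=\frac12\Big|\int f\,[\mathcal A\cdot,\nabla\theta]f\Big|\lesssim\|\theta\|_{H^4}\|f\|_{L^2}^2 .$$
This controls the term in which all derivatives fall on the velocity. Incompressibility and the Moser inequalities control the other terms. For the vector $\theta=(\theta_a)$ we obtain $\frac d{dt}\|\theta\|_{H^m}\le C_{m,n}\|\theta\|_{H^4}\|\theta\|_{H^m}$ for $m\ge4$, and the corresponding $L^2$ estimate for differences. The assertions follow by mollification and Gronwall's lemma. ∎

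By uniqueness the solution is symmetric under $x\mapsto-x$. Let $z_a=\gamma_a^{-1}\int x\theta_a\,dx$, and write
$$\theta_a=\gamma_a\delta_k^{-2}\,\Theta_a\Big(t,\frac{x-z_a}{\delta_k}\Big),\qquad\tilde u_a(t,y)=u_a(t,z_a+\delta_ky).$$
Then $\Theta_a\ge0$, $\int\Theta_a=1$ and $\int y\Theta_a=0$. Since $K$ is odd,
$$\dot z_a=\chi_k\int\tilde u_a\Theta_a\,dy+\sigma g_k.\tag{3.4}$$
The profile $\Theta_a$ solves (2.1) with
$$\mu_a=\gamma_a\delta_k^{-2-\alpha}=\epsilon\,k^{90+(2+\alpha)M},\qquad w_a=\frac{\chi_k}{\delta_k}\Big(\tilde u_a-\int\tilde u_a\Theta_a\,dy\Big).\tag{3.5}$$

We write $z_{(k,\pm1,1)}=z_k^\pm=Z_k\pm\xi_k/2$ and call this pair *dipole $k$*. Its self-induced velocity is $c_k=-\Gamma_kK(\xi_k)$.

## 4. A priori estimates

Call $T\le1$ *good* if the solution exists on $[-1,T]$ and satisfies the following there, at every level:

- **(B1)** $|\xi_k-\xi_k^0|\le10^{-3}d_k$ and $|Z_k-Z_k^0|\le10^{-3}\rho_k$.
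- **(B2)** $|\partial_t^j\partial_y^\beta w_a|\le k^M$ on $B_3$ for $j+|\beta|\le20$.
- **(B3)** $|Z_k-Z_{k+1}|\ge Rd_k$ if $k<n$.

Here $R\ge10$. Times near $-1$ are good. All estimates below are made on a good interval.

Proposition 2 applies to every core with $\nu=k^M$. Thus $\theta_a$ is supported within $3\delta_k$ of $z_a$, and the dipoles of level $k$ lie within $d_k$ of $\pm Z_k$. By (3.1), (3.2), (B1) and (B3):

- **(G1)** The centres of two dipoles of levels $k\le l$ are at least $\rho_k/10$ apart. The only exceptions are the pairs $(Z_k,Z_{k+1})$ and $(-Z_k,-Z_{k+1})$ during $W_k$.
- **(G2)** The centres of two cores of levels $k\le l$ are at least $d_k/2$ apart.
- **(G3)** All levels $l\ge k+2$ lie in $\{|x|\le\rho_k/10\}$, while level $k$ lies in $\{|x|\ge\rho_k/4\}$.

### 4.1. The external fields vary slowly

**Lemma 6.** There is $C_1$, independent of $M$, such that $|\partial_t^j\partial_y^\beta w_a|\le k^{C_1}$ on $B_3$ for $j+|\beta|\le20$.

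*Proof.* In this proof, exponents $C$ may depend on the number of derivatives but not on $M$. We show by induction on $j\le20$ that
$$|\partial_t^jz_a|\le k^Cd_k\quad\text{for all }a.\tag{4.1}$$
For $j=0$ this holds because $|z_a|\lesssim\rho_k\lesssim U_k=k^{90}d_k$. Assume it up to order $j$.

For a core $b$ of level $l$,
$$K*\theta_b(x)=\gamma_b\int K(x-z_b-\delta_ly)\,\Theta_b(y)\,dy .$$
Differentiate this at a point with $r=|x-z_b|\ge d_l/4$. When time derivatives fall on $\Theta_b$, use (2.2). It costs a factor $l^M$ and gains a factor $(\delta_l/d_l)^2=l^{-2M}$. Therefore, for every fixed $m$,
$$|\partial_t^j\nabla^mK*\theta_b(x)|\le l^Cd_l^{2+\alpha}r^{-1-\alpha-m}.\tag{4.2}$$

We claim that
$$|\partial_t^j\nabla^mu_a|\le k^Cd_k^{1-m}\quad\text{for }|x-z_a|\le3\delta_k.\tag{4.3}$$
For the levels $l\ge k-1$, use (4.2), (G2) and $\sum_{l\ge k-1}l^C(d_l/d_k)^{2+\alpha}\le k^{C'}$. For a level $l\le k-2$, (4.2) and (G3) give the bound $l^Cd_l^{1-m}$ on a disc centred at the origin that contains the core $a$. This suffices if $m\ge1$. For $m=0$, the total field of level $l$ is odd in $x$. The bound for $m=1$ then gives $l^C|x|\le k^{C'}d_k$. Summing over $l$ proves (4.3).

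The chain rule now gives
$$|\partial_t^j\nabla_y^m\tilde u_a|\le k^Cd_k(\delta_k/d_k)^m\quad\text{on }B_3 .$$
In $\partial_t^j\int\tilde u_a\Theta_a$, the terms in which $\Theta_a$ is differentiated are at most
$$k^Mk^Cd_k(\delta_k/d_k)^2=k^C\delta_k,$$
by (2.2). The remaining term is an average of $\partial_t^j\tilde u_a$. It differs from any value of that function on $B_3$ by at most $k^C\delta_k$.

The derivatives of $\chi_k$ and of $g_k/d_k$ are bounded by $k^C$. Thus (3.4) gives (4.1) at order $j+1$, and (3.5) gives the bound on $w_a$. ∎

Fix $M=\max(200,C_1+1)$. Then (B2) holds strictly.

### 4.2. Motion of the centres

Let $V_k(x)=\Gamma_k\big(K(x-z_k^+)-K(x-z_k^-)\big)$ for $k_0\le k\le n$, and let $V_k=0$ otherwise. Define
$$N_k=\mathbf 1_{W_k}V_{k+1}+\mathbf 1_{W_{k-1}}V_{k-1},\qquad\Sigma_k=k^{-60}+\sum_{k_0\le l\le k}l^4U_ld_l^2\rho_l^{-3}.$$
The $l$-th summand is at most $l^{13}$, and its integral over $[0,1]$ is at most $l^{-50}$. Hence
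$$\Sigma_k\lesssim k^{14},\qquad\int_{-1}^1\chi_k\Sigma_k\,dt=o(1).\tag{4.4}$$

**Lemma 7.** There is a vector $f_k(t)$, the same for both signs, with $|f_k|\lesssim\rho_k\Sigma_k$ and
$$\dot z_k^\pm=\chi_k\big[c_k+N_k(z_k^\pm)+f_k+O(d_k\Sigma_k)\big]+g_k.\tag{4.5}$$

*Proof.* Start from (3.4). In the interaction with the partner core and with the exceptional dipole in (G1), replace each core by a point. This gives $c_k+N_k(z_k^\pm)$. By (G2), the error is $\lesssim U_{k-1}(k-1)^{-M}\lesssim k^{-60}d_k$.

Let $u$ be the field of all the other dipoles. A dipole of level $l$ has zero mass. At distance $r\ge2d_l$ from its centre, the $m$-th derivatives of its field are therefore
$$\lesssim\Gamma_ld_lr^{-2-\alpha-m}\le U_ld_l^2r^{-2-m}.\tag{4.6}$$
By (G1), $|\nabla u|\lesssim\Sigma_k$ within $d_k$ of $Z_k$. So (4.5) holds with $f_k=u(Z_k)$.

It remains to bound $u(Z_k)$. The levels $l\ge k$ contribute $O(U_kd_k^2\rho_k^{-2})$. Level $k-1$ contributes $O(U_{k-1}d_{k-1}^2\rho_{k-1}^{-2})$, and $\rho_{k-1}\lesssim k^4\rho_k$. A level $l\le k-2$ contributes $O(|Z_k|\,U_ld_l^2\rho_l^{-3})$, by oddness and (G3). The sum is $O(\rho_k\Sigma_k)$. ∎

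Call $f_k$ and $O(d_k\Sigma_k)$ the *far terms*. For $t\le2t_k$ we have $\rho_k\lesssim\ell_k$, so they are $O(k^{-46}U_k)$. Up to that time they change $\xi_k$ by $O(k^{-46}d_k)$ and $Z_k$ by $O(k^{-46}\ell_k)$. The displacement during negative times is $O(k^{-60}\ell_k)$. We also use throughout that $c_k/U_k$ is a Lipschitz function of $\xi_k/d_k$.

Dipole $k$ has no encounter before $s_k$. Hence, for $k<n$ and $t\le s_k$,
$$|\xi_k-\xi_k^0|\lesssim k^{-46}d_k,\qquad|Z_k-Z_k^0|\lesssim k^{-46}\ell_k.\tag{4.7}$$
For $k=n$ the same holds up to time $s_{n-1}$, after subtracting $\int_0^tg_n$ from $Z_n$.

In the window $W_k$, $k<n$, use the variables
$$\tau=\frac{U_k(t-t_k)}{d_k},\qquad\zeta=\frac{Z_{k+1}-Z_k}{d_ke_k}.$$
At both ends of the window, $|\tau|\simeq k^{29}$. As in (4.6), $|\nabla^mV_k|\lesssim U_kd_k^{-m}|\zeta|^{-2-m}$ near dipole $k+1$. Near dipole $k$, the field $V_{k+1}$ obeys the same bound with an extra factor $\eta_k$.

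For large $R$, (4.5) thus gives
$$\Big|\frac{d\zeta}{d\tau}+1\Big|\le\frac12.\tag{4.8}$$
Over any part of the window, the increments of the separation vectors satisfy
$$\frac{|\Delta\xi_{k+1}|}{d_{k+1}}\lesssim k^{-46}+\int|\zeta|^{-3}d\tau,\qquad\frac{|\Delta\xi_k|}{d_k}\lesssim k^{-46}+\eta_k\int|\zeta|^{-3}d\tau.\tag{4.9}$$

Let $r_k\ge R$ be the infimum of $|\zeta|$ over the good part of $W_k$, and put $r_n=\infty$. By (4.8), $\int|\zeta|^{-m}d\tau\lesssim r_k^{1-m}$ for $m=2,3$. In particular, during $W_k$ the terms $N_k$ and $N_{k+1}$ displace the centres by $O(d_k)$. For $t\le s_{k-1}$ we obtain
$$|\xi_k-\xi_k^0|\lesssim(k^{-46}+\eta_kr_k^{-2})\,d_k,\qquad|Z_k-Z_k^0|\lesssim k^{-6}\ell_k\le k^{-3}\rho_k.\tag{4.10}$$

After $s_{k-1}$, dipole $k$ has at most one more encounter, and $\rho_k$ is increasing. By (4.4), (4.5) and (4.9), for all later times,
$$|\xi_k-\xi_k^0|\lesssim(R^{-2}+o(1))\,d_k,$$
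$$|Z_k-Z_k^0|\lesssim k^{-6}\ell_k+d_{k-1}+(R^{-2}+o(1))\rho_k\lesssim(R^{-2}+o(1))\rho_k .$$
So (B1) also holds strictly if $R$ and $k_0$ are large.

Let $T^*(\lambda)$ be the supremum of the good times. By Proposition 2, (G2) and Lemma 5, the solution extends beyond $T^*$, and $T^*$ is good. Only (B3) can become an equality, and by (G1) this can happen only inside a window. We have proved the following.

**Proposition 8.** Either $T^*=1$, or $T^*\in W_k$ for some $k_0\le k<n$ and $|\zeta|=R$ at time $T^*$.

## 5. Encounters

### 5.1. The limiting problem

Put $V(\zeta)=K(\zeta-i/2)-K(\zeta+i/2)$. A small passive dipole in the frame of a large one obeys
$$\frac{d\zeta}{d\tau}=-1+V(\zeta),\qquad\frac{d\hat\xi}{d\tau}=DV(\zeta)\hat\xi.\tag{5.1}$$
For large $|\zeta|$ we have $|\nabla^mV|\lesssim|\zeta|^{-2-\alpha-m}$.

Let $x,y$ be real with $|y|$ large. The contraction principle, applied to
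$$\zeta(\tau)=x+iy-\tau+\int_{-\infty}^\tau V(\zeta),$$
gives a trajectory with $\zeta+\tau\to x+iy$ as $\tau\to-\infty$. It is unique by Gronwall's lemma. It depends in a $C^1$ way on $(x,y)$ and stays within $O(|y|^{-1-\alpha})$ of $x+iy-\tau$.

The *drift* $\mathcal D(y)=\int_{\mathbb R}V(\zeta)\,d\tau$ does not depend on $x$. It is real, because $\operatorname{Im}\zeta-G(\zeta-i/2)+G(\zeta+i/2)$ is conserved. It is even in $y$, because $V(\bar\zeta)=\overline{V(\zeta)}$. Differentiating the trajectories in $(x,y)$ shows that every solution of the second equation in (5.1) satisfies
$$\hat\xi(+\infty)-\hat\xi(-\infty)=\mathcal D'(y)\operatorname{Im}\hat\xi(-\infty).\tag{5.2}$$

**Lemma 9.** There are arbitrarily large $Y$ with $\mathcal D'(Y)\ne0$.

*Proof.* Since $\mathcal D(y)\to0$ as $y\to\infty$, it suffices to show that $\mathcal D(y)\ne0$ for all large $y$.

Let $\alpha>0$. For $y>0$ we have $\int_{\mathbb R}\operatorname{Re}K(x+iy)\,dx=-c\,y^{-\alpha}$ with $c>0$. Replacing the trajectory by the straight line gives
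$$\mathcal D(y)=c\big[(y+\tfrac12)^{-\alpha}-(y-\tfrac12)^{-\alpha}\big]+O(y^{-3-2\alpha})\sim-\alpha c\,y^{-1-\alpha}.$$

Let $\alpha=0$. Outside the unit disc, $V=\nabla\varphi$ with $\varphi=\arg\frac{\zeta-i/2}{\zeta+i/2}$, which is single valued and vanishes at infinity. Hence
$$0=\int\frac d{d\tau}\varphi(\zeta)\,d\tau=-\mathcal D(y)+\int|V(\zeta)|^2d\tau,$$
so $\mathcal D(y)>0$. ∎

Fix such a $Y\ge4R$, and put $A_*=|\mathcal D'(Y)|/\sqrt2>0$.

### 5.2. One encounter

Suppose that $T^*\ge s_k$. Extrapolate dipole $k+1$ along a straight line from time $s_k$, by setting
$$E_{k+1}=Z_{k+1}(s_k)+(t_k-s_k)\,c_{k+1}(s_k)-Q_k,$$
$$\zeta^*(\tau)=\frac{E_{k+1}}{d_ke_k}+\tau\Big(\frac{c_{k+1}(s_k)}{U_ke_k}-1\Big).$$
The line $\zeta^*$ has slope $-1+O(k^{-2})$. It crosses the imaginary axis at a time $\tau_*$ and a point $iy_k$. We call $y_k$ the *predicted impact parameter*. It satisfies
$$y_k=\operatorname{Im}\frac{E_{k+1}}{d_ke_k}+O\Big(k^{-2}\frac{|E_{k+1}|}{d_k}\Big).\tag{5.3}$$
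By (4.10), $|E_{k+1}|\lesssim k^{-6}\ell_{k+1}\lesssim k^{22}d_k$. Thus $|\tau_*|\lesssim k^{22}$, which is well inside the window.

If $T^*\ge s_{k-1}$, define the normalized deflection
$$A_k=\frac{|\xi_k(s_{k-1})-\xi_k^0|}{\eta_kd_k}.$$

**Lemma 10.** Let $k_0\le k<n$, $T^*\ge s_k$ and $|y_k|\ge Y$. Then $T^*\ge s_{k-1}$. Moreover:

1. If $|y_k|\ge k^{15}$, then $A_k=o(1)$ and $y_{k-1}=o(1)$.
2. If $|y_k|=Y$, then $A_k=A_*+o(1)$ and $|y_{k-1}|\ge k^{15}$.

*Proof.* **Separation.** At time $s_k$ we have $|\zeta-\zeta^*|\lesssim k^{-16}$ by (4.7), and $\operatorname{Re}\zeta\simeq k^{29}$. As long as $\operatorname{Re}\zeta\ge0$, (4.8) bounds the integral of $|\zeta|^{-3}$ up to the current time by $C\max(R,\operatorname{Re}\zeta)^{-2}$. Then (4.5), (4.7) and (4.9) give
$$\Big|\frac d{d\tau}(\zeta-\zeta^*)\Big|\lesssim k^{-46}+\max(R,\operatorname{Re}\zeta)^{-2}.$$
Integrating, we get
$$|\zeta-\zeta^*|\lesssim k^{-16}+\max(R,\operatorname{Re}\zeta)^{-1}\qquad\text{while }\operatorname{Re}\zeta\ge0.\tag{5.4}$$
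Our last requirement on $R$ is that this imply $|\zeta-\zeta^*|\le1$.

Until $\zeta$ reaches the imaginary axis, $|\zeta|\ge\frac9{10}|y_k|-1\ge\frac34|y_k|$. Afterwards, by (4.8), it moves in directions within $\pi/6$ of $-1$. Hence
$$r_k\ge\tfrac34\cos(\pi/6)\,|y_k|\ge|y_k|/2\ge2R .$$
Proposition 8 gives $T^*\ge s_{k-1}$. By (5.4), $\zeta$ crosses the imaginary axis at a time within $2$ of $\tau_*$.

Since $Q_{k-1}=Z_k^0(t_{k-1})$, integrating (4.5) gives
$$E_k=\int_0^{s_{k-1}}(c_k-U_ke_k)\,dt+(t_{k-1}-s_{k-1})\big(c_k(s_{k-1})-U_ke_k\big)+O(d_k).\tag{5.5}$$

**Case 1.** Here $r_k\ge k^{15}/2$. By (4.10), $A_k\lesssim k^{-30}$, and $|c_k-U_ke_k|\lesssim k^{-36}U_k$ up to time $s_{k-1}$. Thus $|E_k|\lesssim k^{-36}\ell_k+d_k\lesssim d_k$. By (5.3), $|y_{k-1}|\lesssim d_k/d_{k-1}=o(1)$.

**Case 2.** Put $\hat\xi=\xi_{k+1}/(d_{k+1}e_k)$. At time $s_k$ it equals $ie^{i\pi/4}+o(1)$, by (4.10). We claim that, within the window,
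$$\hat\xi-\hat\xi\big|_{t=s_k}=\begin{cases}o(1),&\tau\le-k^{25},\\ \mathcal D'(y_k)/\sqrt2+o(1),&\tau\ge k^{25}.\end{cases}\tag{5.6}$$

It suffices to check this along a subsequence of any sequence of such encounters with $k\to\infty$ and $y_k=\pm Y$ fixed. Translate $\tau$ by $\tau_*$. We have $d_{k+1}/d_k\to0$, $U_{k+1}/U_k\to0$, $\eta_k\to0$ and $\xi_k/(d_ke_k)\to i$. So by (4.5), the pair $(\zeta,\hat\xi)$ solves (5.1) up to errors that tend to zero uniformly.

By the Arzelà–Ascoli theorem, a subsequence converges locally uniformly to a solution of (5.1). By (5.4), the limit satisfies $\zeta+\tau\to\pm iY$ as $\tau\to-\infty$. By (4.8) and (4.9), the variation of $\hat\xi$ on $|\tau|\ge L$ is $O(L^{-2}+k^{-46})$ for large $L$. Hence (5.2) applies with $\operatorname{Im}\hat\xi(-\infty)=1/\sqrt2$, and gives (5.6).

Since $K$ is odd, the terms $N_k$ and $N_{k+1}$ cancel exactly in $\frac d{dt}(\Gamma_k\xi_k+\Gamma_{k+1}\xi_{k+1})$ during $W_k$. This total impulse therefore changes by $O(k^{-46}\Gamma_kd_k)=o(\eta_k\Gamma_kd_k)$. Combining this with (5.6) and (4.7), for $\tau\ge k^{25}$ in the window we get
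$$\xi_k=d_ke_k\big(i\pm A_*\eta_k+o(\eta_k)\big),\qquad c_k=U_ke_k\big(1\mp iA_*\eta_k+o(\eta_k)\big),$$
for one choice of sign. In particular, $A_k=A_*+o(1)$.

At all times before $\tau=-k^{25}$ we have $c_k-U_ke_k=o(\eta_kU_k)$. On $|\tau|\le k^{25}$ this difference is $O(\eta_kU_k)$, and that time interval has length $2k^{-5}t_k=o(t_{k-1}-t_k)$. Insert these bounds in (5.5), using (4.7) on $[0,s_k]$. We obtain
$$\frac{E_k}{d_{k-1}e_{k-1}}=\big(\mp iA_*e^{i\pi/4}+o(1)\big)\,\frac{\eta_kU_k(t_{k-1}-t_k)}{d_{k-1}} .$$
The last fraction is $\simeq\eta_kk^{27}\gtrsim k^{17}$. By (5.3), $|y_{k-1}|\gtrsim A_*k^{17}$, which exceeds $k^{15}$ for large $k_0$. ∎

### 5.3. The whole chain

Now fix $k_0$ large.

**Proposition 11.** For every $n>k_0$ and every $A\in[A_*/3,\,2A_*/3]$, there is $\lambda\in[0,1]$ with $T^*(\lambda)=1$ and $A_{k_0}=A$.

*Proof.* For $k=n-1,\dots,k_0$ we construct a compact interval $\Lambda_k$ of parameters with two properties:

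- On $\Lambda_k$ we have $T^*\ge s_k$ and $|y_k|\ge Y$.
- At one endpoint $|y_k|=Y$, and at the other $|y_k|\ge k^{15}$.

By Lemma 5, $y_k$ and $A_k$ are continuous in $\lambda$ where they are defined.

Proposition 8 gives $T^*\ge s_{n-1}$ for all $\lambda$. By (4.7) and the sentence following it,
$$E_n=\lambda n^{-6}\ell_n\,ie_{n-1}+O(n^{-46}\ell_n).$$
So $y_{n-1}=o(1)$ at $\lambda=0$, and $y_{n-1}\simeq n^{22}$ at $\lambda=1$. Decrease $\lambda$ from $1$ until $|y_{n-1}|$ first equals $Y$. This defines $\Lambda_{n-1}$.

Given $\Lambda_k$, Lemma 10 shows that $T^*\ge s_{k-1}$ on it. It also shows that $|y_{k-1}|\ge k^{15}$ at one endpoint and $|y_{k-1}|<Y$ at the other. Move from the first endpoint until $|y_{k-1}|$ first equals $Y$. This defines $\Lambda_{k-1}$.

On $\Lambda_{k_0}$, Lemma 10 and Proposition 8 give $T^*=1$. At its endpoints, $A_{k_0}$ equals $o(1)$ and $A_*+o(1)$. The intermediate value theorem finishes the proof. ∎

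## 6. Proof of Theorem 1

Let $\theta_a^{n,A}$ be the cores given by Proposition 11, restricted to $0\le t\le1$. Constants may now depend on $M$.

**Uniform bounds.** Each core has the form $\mu_a\delta_k^\alpha\,\Theta_a(t,(x-z_a)/\delta_k)$. Here $|\mu_a|\le k^C$, and $\Theta_a$ is supported in $B_3$ and bounded in $C^5$. Scaling and interpolation give, uniformly in $n$, $A$ and $t$,
$$\|\theta_a\|_{W^{s,p}}\lesssim k^C\delta_k^{\alpha+2/p-s}\quad(0\le s<4),\qquad\|\nabla^mK*\theta_a\|_\infty\lesssim k^C\delta_k^{1-m}\quad(m=0,1).\tag{6.1}$$
Since $\delta_k\le(k!)^{-2}$, the first bound is summable over all cores whenever $s<\alpha+2/p$. The second is summable for $m=0$. By (3.3), each fixed core is also Lipschitz in time with values in $L^\infty$, uniformly in $n$ and $A$.

**A common initial datum.** The functions $\theta_a^{n,A}(0)$ do not depend on $A$. By a diagonal argument, choose one subsequence of $n$ along which they converge in $C^4$ for every $a$. Let $\theta^\circ$ be the sum of their limits.

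For each $A$, choose a further subsequence along which every $\theta_a^{n,A}$ converges in $C([0,1];C^4)$, to a limit $\theta_a^A$. Put
$$\theta^A=\sum_a\theta_a^A,\qquad v^A=\sum_aK*\theta_a^A=K*\theta^A .$$
Then $\theta^A(0)=\theta^\circ$ for every $A$.

By (6.1), the velocities converge uniformly. For $t\ge0$ and $n>k$ we have $\chi_k=1$ and $g_k=0$. Passing to the limit in (3.3) therefore gives
$$\partial_t\theta_a^A+v^A\cdot\nabla\theta_a^A=0\quad\text{for every }a.\tag{6.2}$$
Summing over $a$ shows that $\theta^A$ is a weak solution of (1.1).

**Regularity.** The series for $\theta^A$ converges in $C([0,1];W^{s,p})$ for all $0\le s<\alpha+2/p$. Its norm tends to zero as $k_0\to\infty$. The solution has mean zero and is supported in $\{|x|\lesssim U_{k_0}\}$. For such functions the $L^2$ norm controls the $\dot H^{(\alpha-2)/2}$ norm. This proves property 1 and the smallness assertion.

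For $r=|x-x'|\le\frac12$, (6.1) gives
$$|v^A(t,x)-v^A(t,x')|\lesssim\sum_kk^C\min(r,\delta_k)\lesssim r|\log r|^{C+1}.$$
This is property 2.

**Conservation laws.** The cores are $C^1$ solutions of (6.2) with disjoint supports. Let $\Psi\in C^1(\mathbb R)$ have bounded derivative and satisfy $\Psi(0)=0$. Then $\Psi(\theta^A)=\sum_a\Psi(\theta_a^A)$ is transported by $v^A$, so $\theta^A$ is renormalized. Each core conserves its $L^q$ norms, and hence so does $\theta^A$.

Let $\theta_{\le m}$ be the sum of the levels up to $m$, and let $v_{\le m}=K*\theta_{\le m}$. By (6.2),
$$\frac d{dt}\int\theta_{\le m}\,G*\theta_{\le m}=2\int\theta_{\le m}\,v^A\cdot v_{\le m}^\perp .$$
The right side tends to zero uniformly in time, because $v_{\le m}\to v^A$ uniformly. So the Hamiltonian is conserved. This proves property 3.

**The solutions are distinct.** At time $s_{k_0-1}$, let $B$ be the disc with centre $Z_{k_0}^0$ and radius $\rho_{k_0}/100$. It does not depend on $n$ or $A$. By (B1) and (G1), it contains dipole $k_0$ and meets no other core. In each finite system, the first moment over $B$ therefore equals $\Gamma_{k_0}\xi_{k_0}$. Passing to the limit,
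$$\Big|\Gamma_{k_0}^{-1}\int_Bx\,\theta^A(s_{k_0-1},x)\,dx-\xi_{k_0}^0\Big|=A\,\eta_{k_0}d_{k_0}.$$
Different values of $A\in[A_*/3,2A_*/3]$ thus give different solutions with the same initial datum. ∎
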